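\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{{\bf R}}
\newcommand{\HH}{{\bf H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\Dir}{{\cal D}}
\newcommand{\im}{\mathop{\rm Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\Large\bf A Note on Higher Dimensional Instantons\\[2mm] and Supersymmetric Cones}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study $Spin(7)$ instantons whose energy concentrates on a singular cycle.
Kanno argued, and Tian proved, that a cycle on which instantons concentrate is
calibrated. The converse is known for smooth compact cycles under
unobstructedness assumptions, and for certain complex cones. We prove it for
every Cayley cone with smooth link. A four dimensional cone in $\R^8$ with smooth
link is the pure bubbling tangent cone of an $SU(2)$ instanton on a punctured
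ball if and only if it is a Cayley cone. The same holds for tangent cones at
infinity. No assumption is made on the symmetry, the topology or the
deformations of the cone. The instanton is asymptotic to a family of four
dimensional instantons whose size and phase are given by a harmonic spinor.
\end{abstract}

\section{Introduction}

Instantons in more than four dimensions can shrink onto cycles of codimension
four, and they can also have singularities that cannot be removed. Both
phenomena enter any compactification of their moduli space \cite{DT,DS}. In this
article we consider points where the two occur together, and we determine which
cones with smooth link can appear there.

We work with the octonionic instanton equation \cite{CDFN} on $\R^8$,
\begin{equation}
\Omega\wedge F=*F , \label{inst}
\end{equation}
where $\Omega$ is the Cayley form with the sign used in \cite{Kanno}.
Kanno \cite{Kanno} argued by a rescaling that a concentrated instanton is a
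family of four dimensional instantons over a supersymmetric, that is calibrated,
cycle. He expected the moduli of the family to obey a triholomorphic condition.
Tian \cite[Section 4.2]{Tian} proved the first claim: if smooth instantons have
locally bounded energy, then $\Omega$ restricts to a volume form on almost every
tangent plane of their blow-up locus. This applies in particular to the dilations
of a single instanton about a singular point. We ask whether the resulting
necessary condition is sufficient.

A {\it regular cone} is a set $\Sigma=\{rx: r>0,\ x\in L\}$, where the link
$L\subset S^7$ is a closed embedded three dimensional submanifold, possibly
disconnected. Let $A_t$ be the pull-back of an $SU(2)$ connection $A$ under
$x\mapsto tx$. We say that $A$ has the {\it pure bubbling tangent cone} $\Sigma$
at the origin (at infinity) if, as $t\to0$ (as $t\to\infty$), the connections $A_t$
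converge modulo gauge to the trivial connection on compact subsets of
$\R^8\setminus\overline\Sigma$, and
\begin{equation}
|F_{A_t}|^2\,d^8x\ \longrightarrow\ 8\pi^2\,{\cal H}^4|_\Sigma \label{measure}
\end{equation}
as measures on $\R^8\setminus\{0\}$. The norm on $su(2)$ is $|X|^2=-{\rm Tr}\,X^2$.

\begin{theorem}
For a regular cone $\Sigma\subset\R^8$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\Sigma$ is a Cayley cone, for a suitable orientation of its components.
\item[(ii)] There is a smooth $SU(2)$ instanton of finite action on a punctured ball
with pure bubbling tangent cone $\Sigma$ at the origin.
\item[(iii)] There is a smooth $SU(2)$ instanton outside a ball with pure bubbling
tangent cone $\Sigma$ at infinity.
\end{enumerate}
\end{theorem}

By Tian's theorem, each of (ii) and (iii) implies (i). The converse comes from a
more precise statement. Put $r=|x|$. For a real number $m\ne0$ we call a set
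$\{r^m<\ep_1\}$ an {\it end}. It is a punctured ball if $m>0$ and the exterior of a
ball if $m<0$.

\begin{theorem}
There is an absolute constant $\eta>0$ with the following property. Let $\Sigma$ be
a regular Cayley cone with a spin structure. Let $\psi$ be a harmonic section of the
half spinor bundle $S$ of section 2, defined on an end of $\Sigma$, such that
\begin{equation}
r^{1+(1+\eta)m}\le|\psi|\le r^{1+m}. \label{hyp}
\end{equation}
Let $A$ be the family of BPST instantons of size $|\psi|$ defined by $\psi$ in
section 4. Then on a smaller end of $\R^8$ there is an instanton $A+a$, smooth
after a gauge transformation, with
\[
|a|+\rho\,|\nabla_Aa|\le C\,r^{9m/10}\rho^{-1}.
\]
Here $\rho$ is comparable to the distance from $\Sigma$ plus the local size $|\psi|$.
The instanton has pure bubbling tangent cone $\Sigma$, and its action is finite if $m>0$.
\end{theorem}

\noindent We will show that spinors satisfying (\ref{hyp}) exist on every regular
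Cayley cone, for both signs of $m$.

Two kinds of examples are already known. The first lives on smooth cycles. The
triholomorphic condition is now called the Fueter equation \cite{DS,Hay}.
Following work of Brendle \cite{Bre}, Walpuski \cite{Wal} constructed instantons that
concentrate on a smooth compact Cayley submanifold. He assumes that the
submanifold, a background instanton and a Fueter section are given and are all
unobstructed. The second kind comes from complex geometry. Chen and Sun \cite{CS}
found singular Hermitian Yang-Mills connections whose tangent cone is a flat
connection together with a non-empty complex bubbling set; see also \cite{Chen}, and
\cite{Li} for a flat tangent cone at infinity. Theorem 1 goes beyond these in two
respects. The cycle is singular and need not be complex, and no auxiliary datum or
genericity is assumed. To our knowledge no singular non-complex cone was known to
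be the bubbling set of a tangent cone. Singularities modelled on a smooth connection
over the sphere, as in \cite{GW}, are of a different type. For Fueter maps the
existence of pure bubbling singularities is raised as an open problem in \cite{Rz}.

Several ideas in the proof are borrowed. The splitting of the linearized equation
into zero modes and a remainder, and the use of different weights for the two parts,
are due to Brendle and Walpuski \cite{Bre,Wal}. The approximate solution is the ADHM
formula \cite{ADHM} with varying data. The reduction of a Dirac equation to a scalar
Green function goes back to \cite{BCCL}. The main new difficulty is that all
homogeneous harmonic spinors on a given cone might have zeros, where the family of
instantons degenerates. We therefore use an inhomogeneous spinor, whose length may
vary by an unbounded factor over the spheres $r={\rm const}$. The approximate inverse
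that we construct gains a fixed power of the small parameter, which is enough to
absorb this variation.

\section{Instanton Equation along a Cayley Cycle}

Write $\R^8=\HH\oplus\HH$ with coordinates $(z,y)$, and let $e_0,\dots,e_3$ be
$1,i,j,k$. Consider
\[
J_q(z,y)=(zq,-yq)\quad(q\in\im\HH),\qquad K_p(z,y)=(-\bar py,pz)\quad(p\in\HH).
\]
The maps $J_{e_1},J_{e_2},J_{e_3},K_{e_0},\dots,K_{e_3}$ are anticommuting complex
structures. Their two-forms span the summand $\Lambda^2_7$ of a $Spin(7)$ structure,
and (\ref{inst}) says that $F$ is orthogonal to this summand. So the equation is
$F_7=0$, where $F_7=(F^0,F^1)$ and
\begin{equation}
\begin{split}
F^0(q)&=\frac12\sum_a\Big[F\big((e_a,0),(e_aq,0)\big)-F\big((0,e_a),(0,e_aq)\big)\Big],\\
F^1(p)&=\sum_aF\big((e_a,0),(0,pe_a)\big).
\end{split}\label{comp}
\end{equation}
We call $F^1$ the mixed part.

The Cayley planes are the images of $\{y=0\}$ under $Spin(7)$. The stabilizer of this
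plane is $Sp(1)^3/\pm1$, acting by $(z,y)\mapsto(q_-z\bar q_+,\,q_Uy\bar q_+)$
\cite{HL}. Let $\Sigma$ be a regular Cayley cone. Its link is an orientable three
manifold, so $\Sigma$ is spin. A spin structure lifts the bundle of adapted frames
along $\Sigma$ to an $Sp(1)^3$ bundle. The Levi-Civita and normal connections define a
connection on it (see \cite[Section 6]{Mc}). We use the associated bundles
\[
N:\ y\mapsto q_Uy\bar q_+,\qquad S:\ \psi\mapsto\psi\bar q_+,\qquad U:\ v_1\mapsto q_Uv_1 .
\]
Here $N$ is the normal bundle and $S$ is a half spinor bundle. Put $V=N\oplus S$, and
let $V'$ be defined in the same way with $q_-$ in place of $q_+$. The operator
\[
\Dir:\Gamma(V)\to\Gamma(V'),\qquad \Dir u=\sum_a(\nabla_au)\,\bar e_a
\]
is elliptic. On $S$ it is the ordinary Dirac operator, and there it commutes with
left multiplication by quaternions.

We will use one standard fact about cones \cite{MP,LM}. Let a first order elliptic
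operator on a cone over a closed manifold commute with dilations. Measure a section by
$\sup_{t>0}t^{-\nu}(\cdots)$, where $(\cdots)$ is its $C^{k,\alpha}$ norm on the shell
$t/2\le r\le2t$ after dilation to $t=1$. Then, for all $\nu$ outside a discrete set, the
operator is an isomorphism from the space with $k=1$ to the space with $k=0$. We call
such $\nu$ non-critical, and we call the inverse the {\it cone inverse}. We apply this to
$\Dir$ on $\Sigma$, and to the flat operator $D_0b=(d^*b,(db)_7)$ on $\R^8\setminus\{0\}$.

\section{Harmonic Spinors on Supersymmetric Cones}

In this section we produce the spinor needed in Theorem 2.

\begin{lemma}
Let $\Sigma$ be a regular Cayley cone and $\eta>0$. For every real $m$ with $|m|$
sufficiently large there is a harmonic spinor that satisfies (\ref{hyp}) on an end of $\Sigma$.
\end{lemma}

We may assume that $L$ is connected. Identify spinors along each ray by parallel
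transport. Then $r^\mu\varphi$ is harmonic exactly when $D_L\varphi=(\mu+3/2)\varphi$,
where $D_L$ is, up to sign, the Dirac operator of $L$. Let $\varphi_k$ be orthonormal
eigenspinors with eigenvalues $\Lambda_k$. The local Weyl law \cite{CDV} states that
\[
\sum_{0<\pm\Lambda_k<\Lambda}|\varphi_k(x)|^2=c\,\Lambda^3+o(\Lambda^3),\qquad c>0,
\]
uniformly in $x\in L$ and for either sign.

Put $\tau=\eta/6$ and $\ep=r^m$. Consider the homogeneous harmonic spinors of degree
$1+m'$ with $1+\tau\le m'/m\le1+2\tau$. They have a real basis
\[
r\,\ep^{1+\tau+\tau_j}\varphi_j,\qquad0\le\tau_j\le\tau,\quad j=1,\dots,n .
\]
By the Weyl law the $\varphi_j$ have no common zero when $|m|$ is large. Their span is
invariant under left multiplication by $\HH$, so they span every fibre of $S$.
For ${\bf c}$ in the unit ball of $\R^n$ put
\[
\psi=r\,\ep^{1+\tau}\,\widehat\psi,\qquad
\widehat\psi(\ep,x)=\sum_jc_j\,\ep^{\tau_j}\varphi_j(x).
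\]
The upper bound in (\ref{hyp}) holds for small $\ep$. The lower bound will follow if
$|\widehat\psi|>\ep^{5\tau}$ for all small $\ep$.

For fixed $(\ep,x)$ with $\ep\le1$, the linear map ${\bf c}\mapsto\widehat\psi\in\R^4$ has
least singular value at least $C^{-1}\ep^\tau$. Hence the set of ${\bf c}$ with
$|\widehat\psi(\ep,x)|\le l$ has measure at most $C(l\ep^{-\tau})^4$. Also $\widehat\psi$ is
uniformly Lipschitz in $x$, and $L$ has an $l$-net of at most $Cl^{-3}$ points. Taking
$l=\ep^{5\tau}$ we obtain
\[
{\rm meas}\Big\{{\bf c}:\ \min_x|\widehat\psi(\ep,x)|\le\ep^{5\tau}\Big\}
\le C\,l\,\ep^{-4\tau}=C\ep^\tau .
\]
By the Borel-Cantelli lemma we can choose ${\bf c}$ so that the set
\[
Z=\{\ep\in(0,1):\ |\widehat\psi(\ep,x)|^2\le\ep^{10\tau}\ \hbox{for some }x\in L\}
\]
contains only finitely many of the numbers $2^{-k}$.

It remains to pass from this sequence to all small $\ep$. The link is a minimal
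submanifold of $S^7$, so it is real analytic, and so are its eigenspinors \cite{Mor}.
Thus
\[
|\widehat\psi|^2=\sum_{i,j}c_ic_j\,\ep^{\tau_i+\tau_j}\langle\varphi_i,\varphi_j\rangle(x)
\]
is built from real powers and from analytic functions on a compact manifold. So $Z$ is
definable in the structure $\R_{\rm an,exp}$. This structure is o-minimal \cite{DM}, which
means that every definable subset of the line is a finite union of points and intervals.
As $Z$ contains no interval $(0,\ep_1)$, it is disjoint from one. This proves Lemma 1.

\section{A Family of Instantons over the Cone}

Fix a harmonic spinor $\psi$ satisfying (\ref{hyp}) and put $\lm=|\psi|$. For a small
constant $\kappa$, the points $z+y$ with $z\in\Sigma$, $y\in N_z$ and $|y|<3\kappa|z|$ form
a tubular neighborhood of $\Sigma$, which we call the tube.

For a section $\sigma$ of $V$ whose spinor component has no zeros, put
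$\Delta=(y,0)+\sigma(z)$ on the total space of $N$. The vectors $v=(v_1,v_2)\in U\oplus\HH$ with
$v^\dagger\Delta=0$ form a quaternionic line bundle $E$. We give it the connection obtained by
orthogonal projection. For a local unit section $v$ the connection form is
$v^\dagger\nabla v$. Since $1-vv^\dagger=\Delta\Delta^\dagger/|\Delta|^2$, the curvature is
\begin{equation}
F=\frac{\theta\wedge\bar\theta}{|\Delta|^2}+\bar v_1F_Uv_1,\qquad
\theta=v^\dagger\nabla\Delta, \label{curv}
\end{equation}
where $F_U$ is pulled back from $\Sigma$.

At the point $z+y$ we split $\R^8=T_z\Sigma\oplus N_z$. Since $\Omega$ is constant,
(\ref{comp}) holds exactly in this splitting. A vector $X\in T_z\Sigma$ placed at $z+y$ is
horizontal for the normal connection, and it projects to $(1-B_y)^{-1}X$, where $B_y$ is the
shape operator. Hence
\[
\theta(X)=v^\dagger\nabla_{(1-B_y)^{-1}X}\,\sigma\quad(X\in T_z\Sigma),\qquad
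\theta(X)=\bar v_1X\quad(X\in N_z).
\]
The normal components of $F$ are $\bar v_1\,dy\wedge d\bar y\,v_1/|\Delta|^2$. They do not
contribute to $F^0$, because $\sum_ae_aq\bar e_a=0$ for imaginary $q$. So $F^0$ involves only the
components of (\ref{curv}) along $T_z\Sigma$. The mixed part is
\begin{equation}
F^1=\Gamma(\Dir\sigma+{\cal B}\sigma),\qquad
\Gamma(g)(p)=\frac{2\im(v^\dagger g\,\bar p\,v_1)}{|\Delta|^2}, \label{mixed}
\end{equation}
where ${\cal B}\sigma=\sum_a(\nabla_{X_a}\sigma)\bar e_a$ and $X_a=((1-B_y)^{-1}-1)e_a$.
The vectors $X_a$ vanish at $y=0$. We regard $\Gamma(g)$ as a $\Lambda^2_7$ valued form with
$\Gamma(g)^0=0$.

Now take $\sigma=(0,\psi)$, so that $\Delta=(y,\psi)$ and $\Dir\sigma=0$. Away from $\Sigma$ the
bundle $E$ is trivialized by the unit section with $v_2>0$. In this {\it singular gauge} the
connection form is $\im(\bar v_1\nabla v_1)$. Fix a smooth function $\beta$ equal to $1$ on $[0,1]$ and
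to $0$ on $[2,\infty)$, and write $\beta_l=\beta(|y|/(l|z|))$. We multiply the connection form by
$\beta_\kappa$ and extend it by zero. This defines a connection $A$ on an end of $\R^8$.

\medskip
All estimates will be made on a shell $t/2\le r\le2t$ after dilation to $t=1$. Under the dilation
forms are pulled back, sections of $V$ are divided by $t$, and sections of $V'$ keep their length.
On the shell and on any fixed number of its neighbors, $r^m$ is comparable to the small parameter
$\ep=t^m$. By (\ref{hyp}) and interior elliptic estimates,
\[
\lm\ge C^{-1}\ep^{1+\eta},\qquad|\nabla^k\psi|\le C_k\,\ep .
\]
We use the H\"older exponent $\alpha=\eta$, and we write
\[
X\lesssim Y\quad\hbox{for}\quad X\le C\,\ep^{-K\eta}\,Y .
\]
Here $K$ is an absolute constant. The constant $C$ may depend on $\Sigma,\psi,m,\eta$, but not on the
shell. For example $\ep/\lm\lesssim1$ and $\lm^{-\alpha}\lesssim1$. The symbol is used finitely many
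times, and $\eta$ will be fixed in section 6.

Put $\rho=(\lm^2+|y|^2)^{1/2}$ in the tube and $\rho=r$ outside it. For a tensor $T$ let $[T]_k(x)$ be
its $C^{k,\alpha}$ norm on a ball of radius $c\rho(x)$ about $x$, where $c$ is small and fixed. This
norm is computed with $\nabla_A$, and with $\rho(x)$ as the unit of length. For a one-form $a$ and a
two-form $f$ on the shell we define
\[
\|a\|=\sup\rho\,[a]_1,\qquad\|f\|=\sup\rho^2[f]_0 .
\]
For sections $u$ of $V$ and $g$ of $V'$, the symbols $\|u\|$ and $\|g\|$ denote the ordinary
$C^{1,\alpha}$ and $C^{0,\alpha}$ norms on the shell of $\Sigma$. Finally, $T=O(\omega)$ means
$|\nabla^kT|\lesssim\omega\rho^{-k}$ for $k\le3$.

The covariant derivative of the inclusion of $E$ in $U\oplus\HH$ is $-\Delta\bar\theta/|\Delta|^2$,
and $|v_1|=\lm/\rho$. Differentiating repeatedly we find
\[
v=O(1),\qquad v_1=O(\ep/\rho),\qquad\theta=O(\ep/\rho),\qquad\theta|_{T\Sigma}=O(\ep).
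\]
In the singular gauge $A=O(\ep^2/\rho^3)$ for $|y|\ge\lm$. By (\ref{curv}) and (\ref{mixed}) both $F^0$
and $F^1$ are $O(\ep^2/\rho^2)$. Where $\beta_\kappa$ varies, the whole curvature is $O(\ep^2)$. Therefore
\begin{equation}
\|(F_A)_7\|\lesssim\ep^2 . \label{error}
\end{equation}

Next we vary $\sigma$ in the direction of a section $u$ of $V$, and denote the variation by a dot. In the
gauge $v^\dagger\dot v=0$ we have $\dot v=-\Delta\,u^\dagger v/|\Delta|^2$. The variation of the
connection, cut off as before, is
\[
a[u]=\beta_\kappa\,\frac{2\im(v^\dagger u\,\bar\theta)}{|\Delta|^2}.
\]
Its normal components are $O(\ep/\rho^3)u$ and its tangential components are $O(\ep/\rho^2)u$. Hence
\begin{equation}
\|a[u]\|\lesssim\ep^{-1}\|u\|,\qquad
\big\|\,[a[u]\wedge a[u']]^1\big\|\lesssim\ep^{-1}\|u\|\,\|u'\| . \label{au}
\end{equation}
In the second estimate we used that the mixed part pairs a normal component with a tangential one.

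Where $\beta_\kappa=1$ we have $d_Aa[u]=\dot F$. Since $\Dir\sigma=0$, the variation of (\ref{mixed}) consists of
$\Gamma(\Dir u)$, of $\Gamma({\cal B}u)$, and of terms in which $v$ or $|\Delta|$ is varied against
${\cal B}\sigma=O(\ep\rho)$. As $\dot v=O(1/\rho)u$, all terms but the first have the form
$O(\ep/\rho^2)u+O(\ep/\rho^2)\nabla u$. The same is true of $\dot F^0$, because
$\theta|_{T\Sigma}=O(\ep)$, $\dot\theta|_{T\Sigma}=O(1)u+O(1)\nabla u$ and $v_1=O(\ep/\rho)$. Where $\beta_\kappa$
varies, both $d_Aa[u]$ and $\Gamma(\Dir u)$ have this form. We obtain
\begin{equation}
\big\|(d_Aa[u])_7-\beta_\kappa\Gamma(\Dir u)\big\|\lesssim\ep\,\|u\| . \label{lin}
\end{equation}

We also need the projection onto the zero modes. Since $\psi$ has no zeros, we can choose local frames in
which $\psi=\lm$ is real. The connection forms of these frames, the derivative of $\log\lm$, and their
higher derivatives are $\lesssim1$. In the {\it regular gauge} $v=(\lm,-\bar y)/\rho$ the connection on
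each fibre is the BPST instanton
\begin{equation}
I_\lm=\frac{\im(y\,d\bar y)}{\lm^2+|y|^2},\qquad
|F_{I_\lm}|^2=\frac{48\lm^4}{(\lm^2+|y|^2)^4}. \label{bpst}
\end{equation}
In the same gauge $\Gamma(g)=\phi^\lm_g$, where for $\xi\in\HH^2$
\[
\phi^\lm_\xi(p)=\frac{2\lm\im\big((\lm\xi_1-y\xi_2)\bar p\big)}{(\lm^2+|y|^2)^2}.
\]
As a one-form on the fibre, $\phi^\lm_\xi$ is the variation of $I_\lm$ under a constant change $\xi$ of $\Delta$.
The map $\xi\mapsto\phi^\lm_\xi$ is injective and $\phi^\lm_\xi(y)=\lm^{-2}\phi^1_\xi(y/\lm)$. So the
$L^2$ inner products of these forms do not depend on $\lm$.

Put $s=\ep^{4/5}$; in cutoff functions we read $\ep$ as $|z|^m$. For a $\Lambda^2_7$ valued form $f$, we define
the section $\Pi f$ of $V'$ by the condition
\[
\beta_sf^1-\Gamma(\Pi f)\ \perp\ \phi^\lm_\xi\quad\hbox{in }L^2(N_z),
\qquad\hbox{for all $z$ and $\xi$}.
\]
The components of $\Pi f$ are fixed linear combinations of the integrals
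\[
\lm(z)^2\int_{\R^4}\big\langle(\beta_sf^1)(z,\lm(z)y),\,\phi^1_\xi(y)\big\rangle\,d^4y .
\]
Including the factor $\lm^2$, the integrand is at most $C(1+|y|)^{-5}\|f^1\|$. On its support, the points
$(z,\lm(z)y)$ and $(z',\lm(z')y)$ are at distance $\lesssim|z-z'|$. So the H\"older seminorm of the integral is
$\lesssim\lm^{-\alpha}\|f^1\|$, and
\begin{equation}
\|\Pi f\|\lesssim\|f^1\| , \label{proj}
\end{equation}
where the right hand side is taken in the tube, over the shell and its neighbors.

\section{Linearized Equation on the Flat Model}

Consider on $\HH\oplus\HH$ the pull-back of $I_\lm$, with constant $\lm$ and $\rho=(\lm^2+|y|^2)^{1/2}$.
Let $L_\lm b=(d_{I_\lm}b)_7$.

\begin{lemma}
Suppose that $[h]_0\le\rho^{-5/2}$, and that $h^1(z,\cdot)$ is $L^2$ orthogonal to all $\phi^\lm_\xi$ for every $z$.
Then $L_\lm b=h$ has a solution, depending linearly on $h$, with $[b]_1\le C\rho^{-3/2}$. The constant $C$ is
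independent of $\lm$.
\end{lemma}

By scaling we take $\lm=1$. Regard the components $b_z,b_y$ of $b$ as functions with values in $\HH\otimes su(2)$,
and put $X=b_y$ and $W=\bar b_z$. In this section quaternions act on the factor $\HH$ only. Define
\[
\delta X=\sum_a\bar e_a\nabla_{y_a}X,\qquad\partial W=\sum_a(\partial_{z_a}W)\,e_a ,
\]
with formal adjoints $\delta^*=-\sum e_a\nabla_{y_a}$ and $\partial^*X=-\sum(\partial_{z_a}X)\bar e_a$.
Left and right multiplications commute, so $\delta$ and $\delta^*$ commute with $\partial$ and $\partial^*$.
The curvature term in $\delta\delta^*$ is $\sum_{a<b}\bar e_ae_b\otimes F_{ab}$, which vanishes for $I_1$. Hence
\[
\delta\delta^*=\nabla_y^*\nabla_y,\qquad\delta\delta^*+\partial\partial^*=\nabla^*\nabla .
\]
Identify $h^0$ and $h^1$ with elements of $\HH\otimes su(2)$ by $h^0(q)=\langle h^0,\bar q\rangle$ and
$h^1(p)=\langle h^1,p\rangle$, taking $h^0$ imaginary. By (\ref{comp}), the equation $L_1b=h$ together with the gauge
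condition $d_{I_1}^*b=0$ is the elliptic system
\begin{equation}
\delta X+\partial W=h^0,\qquad\delta^*W-\partial^*X=h^1 . \label{system}
\end{equation}

The $L^2$ kernel of $\delta$ on $\R^4$ is the tangent space to the framed moduli space of charge one $SU(2)$
instantons, which has dimension eight \cite{AHS,Tau}. It consists of the forms $\phi_\xi=\phi^1_\xi$.
Indeed, $\phi_\xi$ is a variation through instantons, so $\sum_a\nabla_a\phi_\xi(e_aq)=0$ for imaginary $q$.
The identity $\phi_\xi(p)=\phi_{\xi i}(pi)$ gives the same equation for $q=1$.

Let $G$ be the Green function of $\nabla^*\nabla$ on $\R^n$, where $n=4$ or $8$. Kato's inequality \cite{HSU} gives
$|G(x,x')|\le C|x-x'|^{2-n}$. The interior gradient estimate, on a ball about $x'$ of radius
$c\min(|x-x'|,\rho(x'))$, then gives
\[
|\nabla_{x'}G(x,x')|\le C|x-x'|^{2-n}\big(|x-x'|^{-1}+\rho(x')^{-1}\big).
\]
Let $0<\nu<2$, $|j_0|\le\rho^{-2-\nu}$ and $|j_1|\le\rho^{-1-\nu}$. The solution $w=G(j_0+\nabla^*j_1)$ of
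$\nabla^*\nabla w=j_0+\nabla^*j_1$ satisfies
\begin{equation}
|w|\le C\int_{\R^4}\Big(\frac{\rho(y')^{-2-\nu}}{|y-y'|^2}+\frac{\rho(y')^{-1-\nu}}{|y-y'|^3}\Big)d^4y'
\le C\rho^{-\nu}. \label{green}
\end{equation}
For $n=8$ we have first integrated over $z'$. By the Caccioppoli inequality, the root mean square of $\nabla w$ over a
ball of radius $c\rho$ is at most $C\rho^{-1-\nu}$.

We apply this twice. First, on each fibre put $k=G\,\delta h^1$, with $n=4$ and $\nu=3/2$. Then $|k|\le C\rho^{-3/2}$,
and $h^1-\delta^*k$ lies in the $L^2$ kernel of $\delta$. It is also orthogonal to this kernel. For $h^1$ this is the
hypothesis. For $\delta^*k$ it follows by parts, since $|\phi_\xi|\le C\rho^{-3}$. Thus $\delta^*k=h^1$.
Secondly, put $w=G(h^0-\partial k)$, with $n=8$ and $\nu=1/2$. Then
\[
X=\delta^*w,\qquad W=k+\partial^*w
\]
solve (\ref{system}) in the sense of distributions. Their root mean square over a ball of radius $c\rho$ is at most
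$C\rho^{-3/2}$. The interior Schauder estimate for (\ref{system}) now proves Lemma 2.

\section{Exact Solutions and Their Tangent Cones}

Choose $\gamma\in[1.94,1.96]$ so that $m\gamma$ is non-critical for $\Dir$ and $m(\gamma-1/10)$ is non-critical for $D_0$.
This is possible because $m\ne0$. Put
\[
M=\ep^{\gamma-1/10}.
\]
For small $\ep_0$, let $Y$ be the Banach space of H\"older sections $f$ of $\Lambda^2_7\otimes{\rm ad}\,E$, supported in
$\{r^m\le\ep_0\}$, with finite norm
\[
\|f\|_Y=\sup_{\rm shells}\max\big(M^{-1}\|f\|,\ \ep^{-\gamma}\|\Pi f\|\big).
\]
No constant below depends on $\ep_0$. We construct a linear approximate inverse
\[
Pf=a[u]+b_{\rm in}+b_{\rm out}
\]
of $a\mapsto(d_Aa)_7$. We assume $\|f\|_Y\le1$ and write $g=\Pi f$.

\medskip\noindent{\it The zero modes.}
Let $u$ solve $\Dir u=g$ by the cone inverse. Then $\|u\|\le C\ep^\gamma$ on every shell. By (\ref{au}) and (\ref{lin}),
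\begin{equation}
\|a[u]\|\lesssim\ep^{\gamma-1},\qquad
\big\|(d_Aa[u])_7-\beta_\kappa\Gamma(g)\big\|\lesssim\ep^{\gamma+1}. \label{P0}
\end{equation}

\noindent{\it The inner part.}
Put $R=\ep^{2/5}$. Take a partition of unity $\chi_i$ on the end of $\Sigma$, subordinate to balls of radius $R$ with
centers $z_i$, such that $|\nabla^k\chi_i|\le C_kR^{-k}$ and the doubled balls have bounded overlap. (Before dilation the radius is
$|z_i|^{1+2m/5}$.) Near $z_i$ we use normal coordinates on $\Sigma$, the regular gauge, and the chart
\[
(z,y)\longmapsto z+\frac{\lm(z)}{\lm_i}\,y,\qquad\lm_i=\lm(z_i).
\]
In this chart $v$ does not depend on $z$. So $A=I_{\lm_i}+O(1)$, where the last term comes from the connection of $U$.
For $|z|,|y|\le2R$ the differential of the chart, in the adapted frames, is $1+O(R)$. Hence a one-form $b$ supported in
this region satisfies
\begin{equation}
\|(d_Ab)_7-L_{\lm_i}b\|\lesssim R\,\|b\| . \label{freeze}
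\end{equation}

Regard the components of $h_i=\chi_i\,(\beta_sf-\Gamma(g))$ as functions on all of $\HH\oplus\HH$. The chart rescales each fibre
to size $\lm_i$. So, by the definition of $\Pi$, the mixed part of $h_i$ is exactly orthogonal to the $\phi^{\lm_i}_\xi$.
The term $\beta_sf$ is supported where $\rho\le Cs$, and $[\chi_i\Gamma(g)]_0\lesssim M\lm\rho^{-3}(\rho/\lm)^\alpha$ with
$\alpha\le1/2$. Therefore $[h_i]_0\lesssim Ms^{1/2}\rho^{-5/2}$. Lemma 2 gives $b_i$ with
\[
L_{\lm_i}b_i=h_i,\qquad[b_i]_1\lesssim Ms^{1/2}\rho^{-3/2}.
\]
Put $\zeta_i=\beta(|z|/R)\beta(|y|/R)$ in the chart, and $b_{\rm in}=\sum_i\zeta_ib_i$. Then
$\|b_{\rm in}\|\lesssim M(s/\ep)^{1/2}=M\ep^{-1/10}$.

There are three errors. The derivatives of the $\zeta_i$ contribute $\lesssim M(s/R)^{1/2}=M\ep^{1/5}$. The error
(\ref{freeze}) contributes $\lesssim RM\ep^{-1/10}=M\ep^{3/10}$. Finally, $\sum\zeta_ih_i$ differs from
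$\beta_sf-\beta_\kappa\Gamma(g)$ by a cutoff of $\Gamma(g)$ supported where $\rho\ge R/C$, which contributes
$\lesssim M\ep/R=M\ep^{3/5}$. Thus
\begin{equation}
\|b_{\rm in}\|\lesssim M\ep^{-1/10},\qquad
\big\|(d_Ab_{\rm in})_7-\beta_sf+\beta_\kappa\Gamma(g)\big\|\lesssim M\ep^{1/5}. \label{P1}
\end{equation}

\noindent{\it The outer part.}
In the singular gauge $f_{\rm out}=(1-\beta_s)f$ is an $su(2)$ valued form on $\R^8\setminus\{0\}$. Let $\ell$ be the distance
from $\Sigma$. On balls of radius $c(s+\ell)$ the scaled H\"older norm of $f_{\rm out}$ is $\lesssim M(s+\ell)^{-2}$.

We solve $D_0b=(0,f_{\rm out})$ as follows. Split $f_{\rm out}$ into pieces supported in dyadic shells. Convolve each piece with the
fundamental solution of $D_0$, which is bounded by $C|x|^{-7}$. Since $\Sigma$ is smooth of codimension four in the shell, for
$l\le C$ we have
\[
\int_{B_l(x)}(s+\ell)^{-2}\le C\,l^8\,(s+\ell(x)+l)^{-2}.
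\]
Summing over dyadic $l$, we see that the convolution is $\lesssim M(s+\ell)^{-1}$. Cut it off in a larger shell, away from the
support of the piece. The resulting errors are smooth, with ordinary H\"older norm at most $CM$ on each shell, since the piece has
$L^1$ norm at most $CM$. We remove their sum by the cone inverse of $D_0$. By the Schauder estimate, the solution $b$ has scaled
$C^{1,\alpha}$ norm $\lesssim M(s+\ell)^{-1}$ on balls of radius $c(s+\ell)$.

Put $b_{\rm out}=(1-\beta_\ep)b$. The cutoff equals $1$ on the support of $f_{\rm out}$. On the support of $b_{\rm out}$ we have
$\rho\ge\ep/C$ and $A=O(\ep^2/\rho^3)$. So the errors $d\beta_\ep\wedge b$ and $[A\wedge b_{\rm out}]$ both have norm
$\lesssim M\ep/s$. Thus
\begin{equation}
\|b_{\rm out}\|\lesssim M,\qquad
\big\|(d_Ab_{\rm out})_7-(1-\beta_s)f\big\|\lesssim M\ep^{1/5}. \label{P2}
\end{equation}

\medskip
Adding (\ref{P0}), (\ref{P1}) and (\ref{P2}), we obtain
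\begin{equation}
(d_APf)_7=f-Tf,\qquad\|Tf\|\lesssim\ep^{\gamma+1/10},\qquad
\|b_{\rm in}+b_{\rm out}\|\lesssim\ep^{\gamma-1/5}. \label{param}
\end{equation}

We can now solve the nonlinear equation. Let $\chi=\beta(2r^m/\ep_0)$, and consider
\begin{equation}
f=\chi\Big(Tf-(F_A)_7-\frac12[Pf\wedge Pf]_7\Big). \label{fix}
\end{equation}
If $f$ solves (\ref{fix}), then $(F_{A+Pf})_7=0$ on the end where $\chi=1$. By (\ref{proj}), the contribution of a shell to
$\|\chi h\|_Y$ is
\[
\lesssim\ep^{-\gamma}\big(\ep^{1/10}\|h\|+\|h^1\|\big).
\]
For $f,f'$ in the unit ball of $Y$, the estimates (\ref{error}), (\ref{au}) and (\ref{param}) give the following bounds for this
quantity:
\[
\begin{array}{ll}
h=(F_A)_7:&\ep^{2-\gamma},\\[1mm]
h=Tf:&\ep^{1/10},\\[1mm]
h=[a[u]\wedge a[u']]_7:&\ep^{\gamma-19/10}+\ep^{\gamma-1},\\[1mm]
h=\hbox{the other terms of }[Pf\wedge Pf']_7:\quad&\ep^{\gamma-6/5}.
\end{array}
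\]
Every exponent is at least $1/25$. We now fix $\eta$ so that $K\eta\le1/50$ for all the constants $K\ge1$ that have occurred.
Then the constant, linear and bilinear terms on the right of (\ref{fix}) have norm at most $C\ep_0^{1/50}$. For small $\ep_0$ the
right hand side is a contraction of the unit ball of $Y$. Its fixed point gives an instanton $A+a$, with $a=Pf$ and
\[
\|a\|\le C\ep^{9/10}.
\]
This connection is of class $C^{1,\alpha}$. On small balls it can be put in Coulomb gauge by a $C^{2,\alpha}$ transformation. The
equation is then elliptic, so the connection is smooth in these gauges, and so are the transition functions between them.

It remains to identify the tangent cone. On compact subsets of the dilated shell that miss $\Sigma$, the form $A+a$ tends to zero
in $C^{1,\alpha}$ in the singular gauge. So it converges smoothly to the trivial connection modulo gauge. In the tube, the normal
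components of $F_A$ are given by (\ref{bpst}) where $\beta_\kappa=1$. Their square has integral $8\pi^2-o(1)$ over each fibre, and it
concentrates at $y=0$. The rest of $F_A$, and the difference $F_{A+a}-F_A$, are at most $C\ep^{9/10}\rho^{-2}$. Their $L^2$ norm
on the shell satisfies
\[
\int\ep^{9/5}\rho^{-4}\,d^8x\le C\,\ep^{9/5}\log(1/\ep)\longrightarrow0 .
\]
This proves (\ref{measure}). Before dilation the action in the shell of radius $t$ is at most $Ct^4$, so the total action is finite
when $m>0$. The proof of Theorem 2 is complete. With Lemma 1, applied for both signs of $m$, it gives Theorem 1.

The bound on $a$ also shows that the blow-ups at scale $\lm(z)$ about points $z\in\Sigma$ converge to the BPST instanton as
$|z|^m\to0$. In particular the connection is irreducible. For $m>0$ the singularity cannot be removed, since the action in a ball of
radius $t$ is comparable to $t^4$.

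\medskip
As an example, take the Harvey-Lawson cone \cite{HL}
\[
\Sigma=\{x\in{\bf C}^4:\ |x_1|=|x_2|=|x_3|=|x_4|,\ \ x_1x_2x_3x_4\in i\R_{>0}\}.
\]
It is special Lagrangian, and hence Cayley. Its link is the flat torus $x_j=e^{i\vartheta_j}/2$, with $\sum\vartheta_j$ fixed. A plane
wave $e^{i\sum n_j\vartheta_j}$, where $n\in{\bf Z}^4$, has momentum $k$ with
\[
|k|^2=4\sum n_j^2-\Big(\sum n_j\Big)^2 .
\]
For the periodic spin structure there are eigenspinors of unit length with eigenvalues $\pm|k|$. So Theorem 2 applies directly, with
$\lm=r^\mu$, $\mu=-3/2\pm|k|$ and $m=\mu-1$, whenever $\mu\ne1$. The choice $n=(1,-1,0,0)$ gives an instanton on a punctured ball
whose bubbles have size
\[
\lm=r^{2\sqrt2-3/2}.
\]
The choice $n=0$ gives an instanton outside a ball with $\lm=r^{-3/2}$. The link of a regular complex cone is a circle bundle of non-zero
degree over a curve, so its first Betti number is even. Thus $\Sigma$ is not complex for any constant orthogonal complex structure. Since
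blow-up loci of Hermitian Yang-Mills connections are complex \cite{Tian}, these instantons are not Hermitian Yang-Mills.

\section{Conclusion and Outlook}

We have shown that supersymmetry is the only condition on a regular cone in $\R^8$ for it to be the pure bubbling tangent cone of an
instanton. The picture of a family of four dimensional instantons proposed in \cite{Kanno} is therefore realized on all these singular
cycles. This includes Lotay's cone \cite{Lot}, which does not arise from complex, special Lagrangian or coassociative geometry. For
charge one, the triholomorphic condition on the size and phase is the Dirac equation for $\psi$. By taking direct sums we also obtain any
finite sum of regular Cayley cones with positive integer multiplicities, with a product of copies of $SU(2)$ as the gauge group.

The result is local, and the instantons in (ii) are singular at the vertex. We have not shown that they are limits of smooth instantons on
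the whole ball, or that they extend to a compact $Spin(7)$ manifold. The proof also does not cover $G_2$ instantons. In seven dimensions
the elliptic system contains a Higgs field, which need not vanish for a local solution.

It would be interesting to treat cones with singular links. Our method would then require harmonic spinors that vanish to high order along
the singular set and nowhere else. For complex cones one can also ask when the instanton may be chosen to be Hermitian Yang-Mills, and
compare $\psi$ with the algebraic tangent cones of \cite{CS}.

\begin{thebibliography}{99}
\bibitem{DT} S.K. Donaldson and R.P. Thomas, Gauge theory in higher dimensions, in {\it The Geometric Universe}, Oxford (1998) 31.
\bibitem{DS} S.K. Donaldson and E. Segal, Gauge theory in higher dimensions, II, arXiv:0902.3239.
\bibitem{CDFN} E. Corrigan, C. Devchand, D.B. Fairlie and J. Nuyts, Nucl. Phys. {\bf B214} (1983) 452.
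\bibitem{Kanno} H. Kanno, A note on higher dimensional instantons and supersymmetric cycles, hep-th/9903260.
\bibitem{Tian} G. Tian, Gauge theory and calibrated geometry, I, Ann. of Math. {\bf 151} (2000) 193.
\bibitem{Hay} A. Haydys, Gauge theory, calibrated geometry and harmonic spinors, arXiv:0902.3738.
\bibitem{Bre} S. Brendle, Complex anti-self-dual instantons and Cayley submanifolds, math/0302094.
\bibitem{Wal} T. Walpuski, $Spin(7)$-instantons, Cayley submanifolds, and Fueter sections, arXiv:1409.6705.
\bibitem{CS} X. Chen and S. Sun, Analytic tangent cones of admissible Hermitian-Yang-Mills connections, arXiv:1806.11247.
\bibitem{Chen} X. Chen, Point singularities and bubbling in degenerations of rank-two bundles on threefolds, arXiv:2606.25110.
\bibitem{Li} Y. Li, A note on singular Hermitian Yang-Mills connections, arXiv:1906.10565.
\bibitem{GW} D. Gutwein and Y. Wang, The moduli space of conically singular instantons over an $SU(3)$-manifold, arXiv:2604.06057.
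\bibitem{Rz} J. Rzemieniecki, On bubbling of Fueter maps, arXiv:2608.26803.
\bibitem{ADHM} M.F. Atiyah, V.G. Drinfeld, N.J. Hitchin and Yu.I. Manin, Phys. Lett. {\bf A65} (1978) 185.
\bibitem{BCCL} L.S. Brown, R.D. Carlitz, D.B. Creamer and C. Lee, Phys. Rev. {\bf D17} (1978) 1583.
\bibitem{HL} R. Harvey and H.B. Lawson, Calibrated geometries, Acta Math. {\bf 148} (1982) 47.
\bibitem{Mc} R.C. McLean, Deformations of calibrated submanifolds, Comm. Anal. Geom. {\bf 6} (1998) 705.
\bibitem{MP} V.G. Maz'ya and B.A. Plamenevskii, Math. Nachr. {\bf 81} (1978) 25.
\bibitem{LM} R.B. Lockhart and R.C. McOwen, Ann. Scuola Norm. Sup. Pisa {\bf 12} (1985) 409.
\bibitem{CDV} O. Chervova, R.J. Downes and D. Vassiliev, The spectral function of a first order elliptic system, J. Spectr. Theory {\bf 3} (2013) 317, arXiv:1208.6015.
\bibitem{Mor} C.B. Morrey, Amer. J. Math. {\bf 80} (1958) 198.
\bibitem{DM} L. van den Dries and C. Miller, On the real exponential field with restricted analytic functions, Israel J. Math. {\bf 85} (1994) 19.
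\bibitem{AHS} M.F. Atiyah, N.J. Hitchin and I.M. Singer, Proc. Roy. Soc. London {\bf A362} (1978) 425.
\bibitem{Tau} C.H. Taubes, Stability in Yang-Mills theories, Commun. Math. Phys. {\bf 91} (1983) 235.
\bibitem{HSU} H. Hess, R. Schrader and D.A. Uhlenbrock, Duke Math. J. {\bf 44} (1977) 893.
\bibitem{Lot} J.D. Lotay, Associative submanifolds of the 7-sphere, arXiv:1006.0361.
\end{thebibliography}

\end{document}
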